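\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{a4wide}
\allowdisplaybreaks

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Blow-up of critical norms for Navier-Stokes]{On the blow-up of critical norms for the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-dimensional Navier-Stokes equations are considered in bounded domains with Navier or no-slip boundary conditions, and in the whole space. It is shown that every critical norm $B_{qp}^{3/q-1}$, $p,q<\infty$, tends to infinity at a blow-up time $t_+$, and that it exceeds $(\log\log\frac{1}{t_+-t})^c$ on all dyadic time scales outside a set of density zero. A solution which is bounded by $M$ in one of these norms satisfies $\|u(t)\|_\infty\le\exp\exp(M^C)\,t^{-1/2}$ for $t\le1$. Already for $L_3(\R^3)$ this removes one of the three exponentials from Tao's quantitative form of the Escauriaza-Seregin-\v{S}ver\'ak theorem. The main tool is a backward uniqueness estimate in a large ball, which is moved until it touches the set where the vorticity concentrates.
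\end{abstract}

\maketitle

\section{Introduction}

A critical space is a borderline space of initial data for well-posedness. Working at the borderline has its price as soon as global existence is in question. The life span of solutions is bounded from below on compact subsets of a critical space, but the abstract theory gives no such bound on large balls, see Pr\"uss, Simonett \& Wilke \cite{PSW18}. It therefore leaves two questions open: can a solution break down while its critical norm stays bounded, and if not, how fast does this norm have to grow?

We study these questions for the Navier-Stokes equations
\begin{align}
\begin{split}\label{eq:NS}
\partial_t u-\Delta u+u\cdot\nabla u+\nabla\pi&=0,\quad t>0,\ x\in\Omega,\\
\div u&=0,\quad t>0,\ x\in\Omega.
\end{split}
\end{align}
Throughout, either $\Omega=\R^3$, or $\Omega\subset\R^3$ is a bounded domain with boundary $\Sigma\in C^3$ and outer normal $\nu$. In the second case we impose the \emph{no-slip condition} $u=0$ on $\Sigma$ or the \emph{Navier conditions}
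$$u\cdot\nu=0,\quad P_\Sigma((\nabla u+\nabla u^T)\nu)+\alpha u=0\quad\text{on}\quad\Sigma,$$
where $P_\Sigma=I-\nu\otimes\nu$ and $\alpha\ge0$. Let $\PP$ be the Helmholtz projection and $A=-\PP\Delta$ the corresponding Stokes operator in $L_{q,\sigma}(\Omega)$. We write $\|\cdot\|_q$ for the norm of $L_q(\Omega)$.

For both boundary conditions, Pr\"uss \& Wilke \cite{PW18} identified the critical spaces of \eqref{eq:NS} as the solenoidal Besov spaces $X_{qp}:=B_{qp,\sigma}^{3/q-1}(\Omega)$, which are real interpolation spaces in the scale generated by $1+A$. For $q>3$ they have negative order, and we use the equivalent norm
\begin{equation}\label{eq:norm}
\|f\|_{X_{qp}}:=\|G_f\|_{L_p((0,1),d\tau/\tau)},\qquad G_f(\tau):=\tau^{\frac12-\frac{3}{2q}}\|e^{-\tau A}f\|_q,\qquad 1\le p\le\infty.
\end{equation}
These spaces increase with $p$ and $q$. For $q>3$, the space $X_{q3}$ contains $L_{3,\sigma}(\Omega)$, and $X_{q\infty}$ contains the solenoidal fields of weak $L_3$. If $\Omega=\R^3$, then \eqref{eq:norm} is dominated by the norm of $\dot B_{qp}^{3/q-1}(\R^3)$. Lower bounds for critical norms are therefore strongest for large $p$ and $q$, and we fix $q\in(3,\infty)$ from now on.

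A solution of \eqref{eq:NS} is called \emph{regular} on an interval $J$ if
$$u\in H^1_{n,\loc}(J;L_{n,\sigma}(\Omega))\cap L_{n,\loc}(J;H_n^2(\Omega)^3)\quad\text{for all } n\in[q,\infty).$$
A regular solution on $(0,t_+)$ \emph{blows up at} $t_+<\infty$ if it is unbounded on $(t_+/2,t_+)\times\Omega$. By parabolic regularization, the maximal solutions constructed in \cite{PW18} are regular on $(0,t_+(u_0))$. Since bounded solutions can be continued, they blow up in this sense whenever $t_+(u_0)<\infty$. Our main result is the following.

\begin{The}\label{thm:main}
Let $q\in(3,\infty)$ and $p\in[1,\infty)$. There is a constant $C>0$, depending only on $p$, $q$, $\Omega$ and the boundary condition, such that the following holds for each regular solution $u$ on $(0,t_+)$ and each $M\ge2$.
\begin{enumerate}
\item If $T<t_+$ and $\|u(t)\|_{X_{qp}}\le M$ for all $t\in(0,T]$, then
$$\|u(T)\|_\infty\le\exp\exp(M^C)\,\min\{T,1\}^{-1/2}.$$
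\item If $u$ blows up at $t_+$, then the set $\{t\in(0,t_+):\|u(t)\|_{X_{qp}}\le M\}$ meets at most $\exp(M^C)$ of the intervals
$$J_k:=[t_+-4^{-k},t_+-4^{-k-1}),\quad k\in\N.$$
\end{enumerate}
\end{The}

The second assertion requires no control of $u$ between the times at which its norm is at most $M$. For this reason it yields a genuine limit as well as a rate.

\begin{Cor}\label{cor:rate}
Let $p,q$ be as in Theorem \ref{thm:main}, and suppose that $u$ blows up at $t_+$. Then the following assertions hold, with constants $c,C>0$ independent of $u$.
\begin{enumerate}
\item $\|u(t)\|_{X_{qp}}\to\infty$ as $t\to t_+$.
\item There is a set $\mathcal E\subset\N$, with $\#(\mathcal E\cap[1,n])\le\sqrt n$ for large $n$, such that
$$\|u(t)\|_{X_{qp}}\ge\Big(\log\log\frac{1}{t_+-t}\Big)^c\quad\text{for all positive } t\in J_k,\ k\notin\mathcal E.$$
\item If $\|u(t)\|_{X_{q\infty}}\le M$ on $(0,t_+)$ for some $M\ge2$, then for all $t$ close to $t_+$
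$$\|u(t)\|_{X_{qp}}\ge\exp(-M^C)\Big(\log\frac{1}{t_+-t}\Big)^{1/p}.$$
\end{enumerate}
\end{Cor}

By embedding, these results cover $L_{3,\sigma}(\Omega)$ and all critical spaces of \cite{PW18} in three dimensions. We also obtain a regularity criterion in a slightly supercritical space (Corollary \ref{cor:super}). Finally, we show that mild solutions in $L_\infty(0,T;L_{3,\sigma}(\Omega))$ are regular and unique, without any energy inequality (Theorem \ref{thm:weak}).

For $\Omega=\R^3$, Escauriaza, Seregin \& \v{S}ver\'ak \cite{ESS03} proved that the $L_3$-norm cannot stay bounded up to a blow-up time, and Seregin \cite{Ser12} showed that it tends to infinity. The corresponding statements in $\dot B_{qp}^{3/q-1}(\R^3)$ are due to Gallagher, Koch \& Planchon \cite{GKP16} and to Albritton \cite{Alb18}, see also \cite{AB19}. In the presence of a no-slip boundary, the $L_3$-norm was treated by Seregin \cite{Ser05}, Mikhailov \& Shilkin \cite{MS07}, Barker \& Seregin \cite{BS17} and Albritton \& Barker \cite{AB20}. All of these proofs argue by compactness and give no rate.

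The first rate was found by Tao \cite{Tao21}. For $L_3(\R^3)$ he obtained the first assertion of Theorem \ref{thm:main} with $\exp\exp\exp(M^C)$, and hence the lower bound $(\log\log\log\frac1{t_+-t})^c$ along some sequence of times. Palasek \cite{Pal21} reached two exponentials for axisymmetric solutions, and for certain norms with a weight depending on the distance to an axis. Barker \& Prange \cite{BP21a} quantified Seregin's theorem. They also proved a localized form of Corollary \ref{cor:rate}(3) for $L_3(\R^3)$ and weak $L_3$, with a constant which is doubly exponential in $M$. Hu, Nguyen, Nguyen \& Zhang \cite{HNNZ24} extended Tao's method to a Besov setting under an additional hypothesis on $|u|$, without lowering the number of exponentials.

We know of no earlier double exponential bound for general solutions in $L_3(\R^3)$. In bounded domains we are not aware of any rate, and for spaces of negative order even Corollary \ref{cor:rate}(1) appears to be new there. Our results do not decide whether blow-up occurs for \eqref{eq:NS}; the construction announced in \cite{OAI26}, see also \cite{LR26}, uses an external force. They are confined to three dimensions, and they are not localized near a singular point.

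The general plan of the proof comes from \cite{ESS03,Tao21}. A solution which is large at time $T$ has concentrated vorticity on many length scales $r$, at times $t$ with $T-t\sim r^2$. Carleman estimates show that each of these scales leaves a remainder in $u(T)$, and a critical norm can hold only a limited number of remainders. In \cite{Tao21} the remainder is found in an annulus around a fixed point, on which $u$ has to be small. A pigeonhole argument provides such an annulus only at distance $\exp(M^C)r$, and this costs one exponential.

We do not prescribe where the remainder lies. Instead, we move a ball of radius $M^Cr$ through $\Omega$ until it first touches the set where the vorticity concentrates on the scale $r$. Inside this ball the solution is small, and there is concentration on its boundary. A backward uniqueness estimate in the ball then produces a remainder of size $\exp(-M^C)$. The remainders are added up in frequency rather than in space, so their positions do not matter. As the ball stays inside $\Omega$, we need neither boundary conditions for the vorticity nor a local regularity theory at $\Sigma$.

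Section \ref{sec:Stokes} collects the properties of the Stokes operator which we use. Section \ref{sec:Carleman} contains the two Carleman estimates. In Section \ref{sec:scale} we analyze a single scale, the result being Theorem \ref{thm:scale}. The scales are summed in Section \ref{sec:blowup}.

\section{The Stokes operator and regular solutions}\label{sec:Stokes}

The letters $C$ and $c$ denote large and small positive constants which may change from line to line. They depend only on $\Omega$, the boundary condition and the integrability exponents. Constant factors are absorbed into powers of parameters which are at least $2$. We write $B(x,R)$ for open balls, $B_R=B(0,R)$, and $(\cdot|\cdot)$ for the $L_2$-pairing.

\subsection{Linear estimates and scaling}\label{subsec:linear}

We use the following known facts, see \cite{GS91}, \cite[Chapter 7]{PS16} and \cite{PW18}. For $n\in(1,\infty)$ the operator $-A$ generates an analytic semigroup in $L_{n,\sigma}(\Omega)$, its domain is a closed subspace of $H_n^2(\Omega)^3$, and it has maximal regularity on bounded time intervals. The semigroups are consistent in $n$, and those for $n$ and $n'$ are dual to each other. Moreover,
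\begin{equation}\label{eq:coercive}
(Af|f)\ge\tfrac12\|\nabla f\|_2^2-C\|f\|_2^2,\quad f\in D(A).
\end{equation}
By the Gagliardo-Nirenberg inequalities and duality, we have for $0<t\le2$ and $k\in\{0,1\}$
\begin{align}
\begin{split}\label{eq:smoothing}
\|Ae^{-tA}\PP f\|_n&\le Ct^{-1}\|f\|_n,\\
\|\nabla^ke^{-tA}\PP f\|_{l}&\le Ct^{-\frac k2-\frac32(\frac1n-\frac1l)}\|f\|_n,\quad n\le l\le\infty,\\
[\nabla e^{-tA}\PP f]_{C^{1/2}}&\le Ct^{-\frac34-\frac3{2n}}\|f\|_n,\quad n>6,\\
\|e^{-tA}\PP\div F\|_{l}&\le Ct^{-\frac12-\frac32(\frac1n-\frac1l)}\|F\|_n,\quad n\le l<\infty.
\end{split}
\end{align}
The last operator is defined by $(e^{-tA}\PP\div F|\psi)=-(F|\nabla e^{-tA}\PP\psi)$. Maximal regularity implies that the pressure of the Stokes problem with force $f$ and initial value $0$ satisfies
\begin{equation}\label{eq:MR}
\|\nabla\pi\|_{L_l(0,T;L_n)}\le C\|f\|_{L_l(0,T;L_n)},\quad T\le1,\quad l,n\in(1,\infty).
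\end{equation}
We also need the estimate
\begin{equation}\label{eq:divcurl}
\|\nabla f\|_n\le C(\|\curl f\|_n+\|f\|_n),\quad f\in H_n^1(\Omega)^3\cap L_{n,\sigma}(\Omega),
\end{equation}
see \cite{AS13}.

Let $\Omega^h:=\{x\in\Omega:\dist(x,\Sigma)\ge h\}$, with $\Omega^h=\R^3$ in the whole space case. A tubular neighborhood of $\Sigma$ provides $h_0>0$ with the following property.
\begin{enumerate}
\item[(G)] For $0\le h'<h\le h_0$ the set $\Omega^h$ is connected, $|\Omega^h|\ge|\Omega|/2$, and each point of $\Omega^{h'}$ has distance at most $h-h'$ from $\Omega^h$.
\end{enumerate}

If $0<r\le1$, then $ru(r^2t,rx)$ solves \eqref{eq:NS} in $r^{-1}\Omega$, with friction coefficient $r\alpha$ in the Navier case. By a change of variables, \eqref{eq:coercive}--\eqref{eq:MR} and the Sobolev inequalities hold in $r^{-1}\Omega$ with constants independent of $r$. Property (G) holds there with $h_0/r$ in place of $h_0$.

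\subsection{The local theory}

Let $n\ge2q$ and $Y_n:=H_n^1(\Omega)^3\cap C^{3/2}(\overline\Omega)^3$, where the H\"older norm includes the supremum norms of the function and of its gradient. We apply Kato's iteration \cite{Kat84,Gig86} in the norm
$$\sup_{0<t\le\tau}\big(\|u(t)\|_n+t^{\frac12}\|\nabla u(t)\|_n+t^{\frac3{2n}}\|u(t)\|_\infty\big).$$
The square of this norm bounds $t^{\frac12+\frac3{2n}}\|u\cdot\nabla u\|_n$. By \eqref{eq:smoothing}, the iteration therefore converges if $\tau^{\frac12-\frac3{2n}}\|u(0)\|_n$ is small, and the third line of \eqref{eq:smoothing} bounds the H\"older seminorm of $\nabla u$. This gives the following standard result, uniformly for the domains $r^{-1}\Omega$, $r\le1$.

\begin{Lem}\label{lem:local}
Let $n\in[2q,\infty)$. There is $\varepsilon_n>0$ with the following property. If $u$ is regular at time $t_0$, $\tau\le1$ and $\tau^{\frac12-\frac3{2n}}\|u(t_0)\|_n\le\varepsilon_n$, then $u$ continues as a regular solution to $[t_0,t_0+\tau]$, and
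$$\|u(t_0+t)\|_n+t\|u(t_0+t)\|_{Y_n}\le C\|u(t_0)\|_n,\quad 0<t\le\tau.$$
In particular, if $u$ blows up at $t_+$ and $t_+-t\le1$, then
\begin{equation}\label{eq:Leray}
\|u(t)\|_n\ge\varepsilon_n(t_+-t)^{-\frac12+\frac3{2n}}.
\end{equation}
\end{Lem}

We also recall the interior criterion of Caffarelli, Kohn \& Nirenberg \cite{CKN82}, in the form of \cite[Lemma 2.2]{ESS03}. There is an absolute constant $\varepsilon_*>0$ such that, for a solution which is regular on $[t-\theta^2,t]$ and a ball $B(x,\theta)\subset\Omega$,
\begin{equation}\label{eq:CKN}
\theta^{-2}\int_{t-\theta^2}^t\int_{B(x,\theta)}\big(|u|^3+|\pi|^{3/2}\big)\le\varepsilon_*\quad\Longrightarrow\quad|\nabla^ku(t,x)|\le C\theta^{-1-k},\quad k=0,1,2.
\end{equation}
Here any function of time may be subtracted from $\pi$. For a regular solution, the vorticity $\omega=\curl u$ and $\partial_t\omega$ have continuous spatial derivatives of all orders inside $\Omega$, and
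\begin{equation}\label{eq:vort}
\partial_t\omega-\Delta\omega=-\curl\div(u\otimes u)=\omega\cdot\nabla u-u\cdot\nabla\omega.
\end{equation}

\subsection{Critical norms and the vorticity}

Fix $0\le\varphi\in C_c^\infty(B_1)$ with integral $1$, and let $\varphi_h=h^{-3}\varphi(\cdot/h)$. We measure the vorticity of $f\in L_{q,\sigma}(\Omega)$ on the scale $h\le1$ by
$$\beta_f(h):=h^2\sup_{x\in\Omega^{2h}}|(\varphi_h*\curl f)(x)|.$$
For $x\in\Omega^{2h}$ and a unit vector $e$, the field $\psi=\curl(\varphi_h(x-\cdot)e)$ is solenoidal and has compact support in $\Omega$. Hence $\psi\in D(A)$ and $A\psi=-\Delta\psi$, for either boundary condition. Consequently,
$$e\cdot(\varphi_h*\curl f)(x)=(f|\psi)=(e^{-sA}f|\psi)-\int_0^s(e^{-\tau A}f|\Delta\psi)\,d\tau.$$
We have $\|\psi\|_{q'}+h^2\|\Delta\psi\|_{q'}\le Ch^{-1-3/q}$. Averaging over $s\in(0,h^2)$ yields
$$\beta_f(h)\le Ch^{-1-\frac3q}\int_0^{h^2}\|e^{-\tau A}f\|_q\,d\tau\le C\int_0^{h^2}\frac{\sqrt\tau}{h}\,G_f(\tau)\,\frac{d\tau}{\tau}.$$
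Taking $p$-th powers by Jensen's inequality and summing a geometric series, we arrive at the next lemma.

\begin{Lem}\label{lem:sum}
Let $p\in[1,\infty)$ and $h_1,\dots,h_n\in[h,1]$, where $h>0$. Suppose that each interval $[a,2a]$ contains $h_j$ for at most four indices $j$. Then
$$\sum_{j=1}^n\beta_f(h_j)^p\le C\int_0^1\min\Big\{1,\frac{\sqrt\tau}{h}\Big\}G_f(\tau)^p\,\frac{d\tau}{\tau}\le C\|f\|_{X_{qp}}^p,\quad f\in L_{q,\sigma}(\Omega).$$
\end{Lem}

\section{Carleman estimates}\label{sec:Carleman}

In this section all constants are absolute, $\cP:=\partial_t-\Delta$, and $\|\cdot\|$ is the $L_2$-norm in space and time. Functions are vector valued and have the smoothness of $\omega$ described above.

\subsection{The basic inequality}

Let $z$ be defined on a time interval with right end point $T$. Suppose that $z$ has compact support in space and vanishes near the left end point. Let $\phi$ be a real weight which is smooth, with $\Delta^2\phi=0$, near the support of $z$. Put
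$$\zeta=e^\phi z,\quad V=\partial_t\phi+|\nabla\phi|^2,\quad\cS=-\Delta-V,\quad\mathcal T=\partial_t+2\nabla\phi\cdot\nabla+\Delta\phi.$$
Then $e^\phi\cP z=\cS\zeta+\mathcal T\zeta$, and integration by parts gives
$$2(\cS\zeta|\mathcal T\zeta)=\iint\big(4\nabla^2\phi(\nabla\zeta,\nabla\zeta)+W|\zeta|^2\big)+\int\big(|\nabla\zeta|^2-V|\zeta|^2\big)(T)\,dx,$$
where
$$W=\partial_tV+2\nabla\phi\cdot\nabla V=\partial_t^2\phi+4\nabla\phi\cdot\nabla\partial_t\phi+4\nabla^2\phi(\nabla\phi,\nabla\phi).$$
Therefore
\begin{equation}\label{eq:Carleman}
\|\cS\zeta\|^2+\iint\big(4\nabla^2\phi(\nabla\zeta,\nabla\zeta)+W|\zeta|^2\big)\le\|e^\phi\cP z\|^2+\int(V|\zeta|^2)(T)\,dx.
\end{equation}

We will take $z=\chi f$, where $0\le\chi\le1$ is a cut-off function and $|\cP f|\le K(|f|+|\nabla f|)$ with $K\ge1$. Then
\begin{equation}\label{eq:cutoff}
|\cP z|^2\le3K^2(|z|^2+|\nabla z|^2)+3E^2,\qquad E:=(|\cP\chi|+K|\nabla\chi|)|f|+2|\nabla\chi||\nabla f|.
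\end{equation}
The gradient in $E$ is estimated by Caccioppoli's inequality, that is, by testing $\cP f$ with $f$ times the square of a slightly larger cut-off function.

\subsection{Backward uniqueness in a ball}

The next lemma is a quantitative and local counterpart of backward uniqueness in a half-space \cite{ESS03}. Its point is that the bound $e^{-R}$ holds up to a distance from the lateral boundary which does not depend on $R$. Weights containing the factor $R^2-|x|^2$ also occur in control theory, see \cite{DE18}.

\begin{Lem}\label{lem:BU}
There is a constant $d_0\ge1$ with the following property. Let $0<\ell<T\le1$ and $R>d_0/\ell$. Suppose that
$$|f|\le1,\quad|\cP f|\le|f|+|\nabla f|\quad\text{on }[0,T]\times B_R,\qquad|f(T)|\le e^{-R^3}\quad\text{on }B_R.$$
Then $\|f\|_{L_2((\ell,T)\times B_{R-d_0/\ell})}\le e^{-R}$.
\end{Lem}

\begin{proof}
Let $\mu=48$ and
$$\phi(t,x)=(e^{\mu t}-1)\big(1+e^{-\mu}(R^2-|x|^2)\big).$$
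On $[0,T]\times B_R$ we have
$$\partial_t\phi\ge\mu,\quad\partial_t^2\phi=\mu\,\partial_t\phi,\quad\nabla\phi\cdot\nabla\partial_t\phi\ge\mu|\nabla\phi|^2,\quad\nabla^2\phi\ge-2I.$$
Hence $V\ge\mu$ and $W\ge\mu\,\partial_t\phi+(4\mu-8)|\nabla\phi|^2\ge\mu V$. Furthermore,
$$Z:=\iint\big(|\nabla\zeta|^2+V|\zeta|^2\big)=(\cS\zeta|\zeta)+2\iint V|\zeta|^2\le\frac1\mu\|\cS\zeta\|^2+3\iint V|\zeta|^2.$$
So the left side of \eqref{eq:Carleman} is at least $(\mu/3-8)Z=8Z$. On the other hand, $\iint e^{2\phi}(|z|^2+|\nabla z|^2)\le2Z$. Using \eqref{eq:cutoff} with $K=1$, we obtain
\begin{equation}\label{eq:BU1}
\|e^\phi\chi f\|^2\le3\|e^\phi E\|^2+\int_{B_R}(Ve^{2\phi}|f|^2)(T)\,dx.
\end{equation}

Choose $\chi=1$ where $t\ge R^{-2}$ and $|x|\le R-1$, and $\chi=0$ where $t\le R^{-2}/2$ or $|x|\ge R-1/2$. As $|f|\le1$, Caccioppoli's inequality gives $\|E\|^2\le CR^7$. On the support of $E$ we have $t\le R^{-2}$ or $|x|\ge R-1$, and in both cases $\phi\le C+2R$. Since $V\le CR^2$ and $\phi\le C+R^2$, the last term of \eqref{eq:BU1} is at most $CR^5e^{2R^2-2R^3}\le C$.

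Let $d_0\ge4e^\mu$. For $t\ge\ell$ and $|x|\le R-d_0/\ell$ we have $\chi=1$ and $\phi\ge\ell e^{-\mu}Rd_0/\ell\ge4R$. The square of the norm in question is thus at most $CR^7e^{-4R}$. This is less than $e^{-2R}$ if $d_0$, and with it $R$, is large enough.
\end{proof}

\subsection{Propagation in space}

The second lemma is a form of the classical unique continuation property \cite{SS87}. We include a proof because we need the dependence on the parameters.

\begin{Lem}\label{lem:UC}
There is a constant $C_1$ with the following property. Let $2\le D\le K$ and $\rho,\tau\in[1/K,1]$. Suppose that $|f|\le K$ and $|\cP f|\le K(|f|+|\nabla f|)$ on $(-\tau,\tau)\times B_D$. Then
$$\|f\|_{L_2((-\tau/2,\tau/2)\times B_{D-\rho})}\ge1/K\quad\Longrightarrow\quad\|f\|_{L_2((-\tau,\tau)\times B_1)}\ge\exp(-K^{C_1}).$$
\end{Lem}

\begin{proof}
Choose a smooth function $\vartheta\ge0$ with $\vartheta(t)=0$ for $|t|\le\tau/2$, $\vartheta(t)=4$ for $|t|\ge3\tau/4$, and $|\vartheta'|^2+|\vartheta''|\le CK^2$. For $\lambda\ge1$ and $1/4\le|x|\le D$, let
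$$\phi=\lambda(|x|^{-1}-\vartheta(t)),\qquad b=\lambda|x|^{-3}.$$
Let $\chi$ be supported in $\{|t|<7\tau/8,\ 1/4<|x|<D-\rho/4\}$ and equal to $1$ on $\{|t|\le3\tau/4,\ 1/2\le|x|\le D-\rho/2\}$, with derivatives up to order two bounded by $K^C$.

The matrix $\nabla^2\phi$ has the radial eigenvalue $2b$ and the tangential eigenvalue $-b$, so $W=\partial_t^2\phi+8b|\nabla\phi|^2$. We use
$$\|\cS\zeta\|^2\ge6(\cS\zeta|b\zeta)-9\|b\zeta\|^2=\iint\big(6b|\nabla\zeta|^2-(3\Delta b+6bV+9b^2)|\zeta|^2\big).$$
If $\lambda\ge CK^9$, then \eqref{eq:Carleman} gives
$$\|e^\phi\cP z\|^2\ge\iint\big(2b|\nabla\zeta|^2+(2\lambda^3|x|^{-7}-C\lambda^2K^2)|\zeta|^2\big)\ge c\lambda K^{-7}\iint e^{2\phi}\big(|z|^2+|\nabla z|^2\big).$$
For such $\lambda$, with $C$ large, \eqref{eq:cutoff} yields $\|e^\phi\chi f\|^2\le3\|e^\phi E\|^2$.

Denote the norm of $f$ on $(-\tau,\tau)\times B_1$ by $\varepsilon$. Where $|x|\le1/2$ we have $\phi\le4\lambda$, and the $L_2$-norm of $E$ over this region is at most $K^C\varepsilon$. On the rest of the support of $E$ we have $\phi\le\lambda/(D-\rho/2)$, and $\|E\|\le K^C$. For $|t|\le\tau/2$ and $1/2\le|x|\le D-\rho$ we have $\chi=1$ and
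$$\phi\ge\frac{\lambda}{D-\rho}\ge\frac{\lambda}{D-\rho/2}+\frac{\lambda}{2K^3}.$$
It follows that $1/K\le K^C(e^{4\lambda}\varepsilon+e^{-\lambda/(2K^3)})$. It remains to take for $\lambda$ a sufficiently large power of $K$.
\end{proof}

\section{The nonlinear problem on a single scale}\label{sec:scale}

Put $m=2q$ and $\kappa=1/(4q^2)$. Let $M\ge2$ and $0<r\le1$, and let $u$ be regular on $[T-r^2,T]$. We assume that
\begin{gather}
G_{u(T-r^2)}(\tau)\le M(r^2/\tau)^\kappa,\quad0<\tau\le r^2,\label{eq:H1}\\
r^{1-\frac3{2m}}\|u(T)\|_{2m}+r\|u(T)\|_\infty\ge1.\label{eq:H2}
\end{gather}
Our aim is a lower bound for the vorticity of $u(T)$, provided $r$ is below a suitable negative power of $M$.

We replace $u$ by $ru(T-r^2+r^2t,rx)$. Until Theorem \ref{thm:scale} we write $\Omega$ for the dilated domain $r^{-1}\Omega$; all constants remain independent of $r$. Then $u$ is regular on $[0,1]$, and with $u_0=u(0)$ the assumptions become
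\begin{equation}\label{eq:Hscaled}
G_{u_0}(\tau)\le M\tau^{-\kappa},\quad0<\tau\le1,\qquad\|u(1)\|_{2m}+\|u(1)\|_\infty\ge1.
\end{equation}
We will choose parameters $N$, $1/\rho$, $K$, $R$ in this order, each of them a power of the preceding one, starting from $M$.

\subsection{Splitting of the solution}

We decompose $u$ into a small part and a part of finite energy. This idea is due to Calder\'on \cite{Cal90}, and it was used for Besov spaces on $\R^3$ in \cite{Alb18,AB19}. Here the Stokes semigroup takes the place of the Littlewood-Paley decomposition.

Let $g(\tau)=e^{-\tau A}u_0$, so that
$$u_0=e^{-A}g(1)+2\int_0^1Ae^{-\tau A}g(\tau)\,d\tau,\qquad\|g(\tau)\|_q^q\le M^q\tau^{-\frac{q-3}2-\frac1{4q}}.$$
For a small constant $\varepsilon>0$ put $\eta=\varepsilon^2/M$. Write $g=g_1+g_2$, where $g_1(\tau)$ is the restriction of $g(\tau)$ to the set $\{|g(\tau)|>\eta\,\tau^{-\frac12+\frac1{2q}}\}$. Then
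$$\|g_1(\tau)\|_2^2\le\eta^{2-q}M^q\tau^{\frac3{4q}},\qquad\|g_2(\tau)\|_m\le\varepsilon\tau^{-\gamma},\qquad\gamma:=\frac12-\frac7{8q}\in\Big(0,\frac12-\frac3{2m}\Big).$$
Define
$$w_0=e^{-A}\PP g_1(1)+2\int_0^1Ae^{-\tau A}\PP g_1(\tau)\,d\tau,\qquad v_0=u_0-w_0.$$
By \eqref{eq:smoothing} we have $\|w_0\|_2\le(M/\varepsilon)^C$, and for $0<t\le1$
$$\|e^{-tA}v_0\|_m\le C\varepsilon+C\varepsilon\int_0^1\frac{\tau^{-\gamma}}{t+\tau}\,d\tau\le C\varepsilon t^{-\gamma}.$$
As $u$ is regular at time $0$, the function $g$ is bounded, so $g_1(\tau)=0$ for small $\tau$. Hence $w_0$ belongs to the domain of $A$ in each $L_{n,\sigma}(\Omega)$, $2\le n<\infty$, and $v_0$ is the initial value of a regular solution $v$ of \eqref{eq:NS}.

The function $y(t)=\sup_{s\le t}s^\gamma\|v(s)\|_m$ satisfies $y\le C\varepsilon+Cy^2$, because
$$\int_0^t(t-s)^{-\frac12-\frac3{2m}}s^{-2\gamma}\,ds\le Ct^{-\gamma},\quad 0<t\le1.$$
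For small $\varepsilon$, a continuity argument and Lemma \ref{lem:local} show that $v$ exists on $[0,1]$, that $\|v(t)\|_m\le C\varepsilon t^{-\gamma}$, and that $\|v(t)\|_{Y_m}\le1$ for $t\in[1/4,1]$. We fix such an $\varepsilon$.

The difference $w=u-v$ solves
$$\partial_tw+Aw=-\PP(u\cdot\nabla w+w\cdot\nabla v),\quad w(0)=w_0.$$
This is a linear equation with bounded coefficients, so $w$ is also a strong solution in $L_{2,\sigma}(\Omega)$. Thus
$$\frac12\frac d{dt}\|w\|_2^2+(Aw|w)=(w\cdot\nabla w|v)\le C\|v\|_m\|w\|_2^{1-\frac3m}\|w\|_{H_2^1}^{1+\frac3m}.$$
The integral of $\|v\|_m^{2m/(m-3)}$ over $(0,1)$ is bounded by a constant, since $\gamma<\frac12-\frac3{2m}$. By \eqref{eq:coercive} and Gronwall's lemma, the energy of $w$ is at most $M^C$. This proves the first part of the following proposition.

\begin{Pro}\label{pro:split}
There is $N=M^C$ such that the following assertions hold.
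\begin{enumerate}
\item $u=v+w$, where $\|v(t)\|_{Y_m}\le1$ on $[1/4,1]$ and $\|w\|_{L_\infty(0,1;L_2)}+\|w\|_{L_2(0,1;H_2^1)}\le N$.
\item For each ball $B\subset\Omega$ of radius $1$, with $\pi_B(t)$ the mean value of $\pi(t)$ over $B$,
$$\|u\|_{L_{10/3}((1/2,1)\times B)}+\|\pi-\pi_B\|_{L_{3/2}((1/2,1)\times B)}\le N.$$
\item Each interval $J\subset[1/2,1]$ of length $\ell$ contains an interval of length at least $(\ell/N)^C$ on which $\|u(t)\|_{Y_m}\le(N/\ell)^C$.
\end{enumerate}
\end{Pro}

\begin{proof}
By interpolation, $w$ is bounded by $M^C$ in $L_{10/3}(0,1;L_{10/3})$ and in $L_6(0,1;L_{18/7})$. Let $\chi(t)$ be smooth, equal to $0$ for $t\le1/4$ and to $1$ for $t\ge1/2$. Then $(\chi u,\chi\pi)$ solves the Stokes problem with initial value $0$ and with the sum of the three forces
$$-\chi\,w\cdot\nabla w,\qquad\chi'w-\chi(v\cdot\nabla w+w\cdot\nabla v),\qquad\chi'v-\chi\,v\cdot\nabla v.$$
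These are bounded by $M^C$ in $L_{3/2}(0,1;L_n)$ for $n=9/8$, $n=2$ and $n=m$, respectively. Applying \eqref{eq:MR} to each of them, and then the Sobolev-Poincar\'e inequality on $B$, we obtain (2).

Assertion (3) is a version of Leray's epochs of regularity \cite{Ler34}. The first half of $J$ contains a time $t'$ with $\|w(t')\|_6\le b:=CN\ell^{-1/2}$. We apply \eqref{eq:smoothing} to
$$\partial_tw+Aw=-\PP\div(w\otimes w+v\otimes w+w\otimes v).$$
For $n\in\{6,m\}$ and $t>t'$ this gives
$$\|w(t)\|_n\le C(t-t')^{-\frac14+\frac3{2n}}\,b+C\int_{t'}^t(t-s)^{-1+\frac3{2n}}\big(\|w(s)\|_6^2+\|w(s)\|_6\big)\,ds.$$
The case $n=6$ shows that $\|w(t)\|_6\le Cb$ up to the time $t''=t'+cb^{-4}\le t'+\ell/4$. The case $n=m$ then yields $\|u(t'')\|_m\le b^C$. Finally, we apply Lemma \ref{lem:local} at $t''$ with $\tau=b^{-C}\le\ell/4$, and take the interval $[t''+\tau/2,t''+\tau]$.
\end{proof}

We use (3) for $J=[1/2,3/4]$ and replace $N$ by a power of itself. Then there is an interval $[t_1,t_1+1/N]\subset[1/2,3/4]$ such that
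\begin{equation}\label{eq:epoch}
\|u(t)\|_{Y_m}\le N,\quad t\in[t_1,t_1+1/N].
\end{equation}
From now on $N$ and $t_1$ are fixed.

\subsection{The concentration set}\label{subsec:conc}

For $0<\rho\le1/N$ let $u_\rho=\varphi_\rho*u$ and $\omega_\rho=\varphi_\rho*\omega$. We call the closed set
$$\cC:=\Big\{x\in\Omega^{2\rho}:\ \max_{t\in[t_1,1]}|\omega_\rho(t,x)|\ge\rho\Big\}$$
the \emph{concentration set}. In this subsection and the next, no constant depends on $\rho$.

We first show that $\cC$ is not empty. By \eqref{eq:Hscaled} and Lemma \ref{lem:local} with $n=2m$, we have $\|u(t_1)\|_{2m}\ge c$. We combine \eqref{eq:divcurl} with the Gagliardo-Nirenberg inequality in the original domain and dilate the result. This gives
$$\|u(t_1)\|_{2m}\le C\|u(t_1)\|_m^{1-a}\big(\|\omega(t_1)\|_{2m}+r\|u(t_1)\|_{2m}\big)^a,\qquad a=\frac3{2m+3}.$$
If $r\le N^{-C}$ with $C$ large, then \eqref{eq:epoch} implies $\|\omega(t_1)\|_{2m}\ge N^{-C}$. Since $\|\omega\|_{2m}^2\le\|\omega\|_m\|\omega\|_\infty$, there is a point at which $|\omega(t_1)|\ge N^{-C}$. By (G), some $x\in\Omega^{2\rho}$ lies within distance $2\rho$ of this point. The H\"older bound in \eqref{eq:epoch} yields
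$$|\omega_\rho(t_1,x)|\ge N^{-C}-CN\rho^{1/2}\ge\rho,$$
provided $\rho$ is below a suitable negative power of $N$.

Next, concentration persists for a definite time. Mollifying \eqref{eq:vort} and using Proposition \ref{pro:split}(1), we find for $x\in\Omega^{2\rho}$ and $t\in[t_1,1]$
$$|\partial_t\omega_\rho(t,x)|\le C\rho^{-6}\int_{B(x,\rho)}\big(|u(t)|+|u(t)|^2\big)\le C\rho^{-6}N^2.$$
Put $\ell=\rho^9$ and let $\rho\le c/N$. For each $x\in\cC$ there is then an interval $I_x\subset[t_1+\ell,1]$ of length $\ell$ on which $|\omega_\rho(t,x)|\ge\rho/2$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:persist}
\|\omega(t)\|_{L_2(B(x,\rho))}\ge c\rho^{5/2}\ge\rho^3,\quad t\in I_x.
\end{equation}

Finally, \eqref{eq:persist} shows that the integral of $|\nabla w|^2+|\nabla v|^m$ over $(1/2,1)\times B(x,\rho)$ is at least $\rho^C$, whereas its integral over $(1/2,1)\times\Omega$ is at most $N^2+1$. So a $1$-separated subset of $\cC$ has at most $\rho^{-C}$ points. We summarize these facts.

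\begin{Lem}\label{lem:conc}
There is a constant $C_2$ such that for $r,\rho\le N^{-C_2}$ the set $\cC$ is nonempty and compact, and is covered by $\rho^{-C}$ balls of radius $1$. For each $x\in\cC$, estimate \eqref{eq:persist} holds on an interval $I_x\subset[t_1+\ell,1]$ of length $\ell=\rho^9$.
\end{Lem}

\subsection{Smallness away from the concentration set}

The following lemma holds on all of $[t_1,1]$, with no loss at the left end point. This is the reason for starting the time interval with \eqref{eq:epoch}.

\begin{Lem}\label{lem:small}
There is a constant $C_3\ge C_2$ such that the following holds for $\rho=N^{-C_3}$ and $L=\rho^{-1/2}$. If $B(x,L+3)\subset\Omega^{2\rho}\setminus\cC$, then
$$|u(t,x)|+|\nabla u(t,x)|\le\tfrac12,\qquad\|u(t)\|_{C^{3/2}(B(x,1))}\le N^C,\qquad t\in[t_1,1].$$
\end{Lem}

\begin{proof}
Let $y\in B(x,3)$ and $t\in[t_1,1]$. In $B(y,L)$ the field $u_\rho(t)$ is solenoidal, and its curl is bounded by $\rho$. It is therefore the sum of a harmonic field and of the Biot-Savart integral of $\omega_\rho(t)$ over $B(y,L)$, and the latter is bounded by $CL\rho$. The mean value property and Proposition \ref{pro:split}(1) give
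\begin{equation}\label{eq:weaksmall}
|u_\rho(t,y)|\le CL\rho+CL^{-3}\int_{B(y,L)}|u_\rho(t)|\le CN\rho^{\frac3{2m}}.
\end{equation}

Now let $y\in B(x,2)$ and $B=B(y,1)$. By Proposition \ref{pro:split}(1), the norm of $u-u_\rho$ in $L_2((t_1,1)\times B)$ is at most $CN\rho$. Using \eqref{eq:weaksmall} and interpolating with the $L_{10/3}$-bound, we obtain
$$\|u\|_{L_3((t_1,1)\times B)}\le CN\rho^{\frac1{4m}}.$$
In $B$ we write $\pi-\pi_B=\pi_1+\pi_2$, where $\pi_1=(-\Delta)^{-1}\div\div(1_Bu\otimes u)$ is computed in $\R^3$ and $\pi_2$ is harmonic. We estimate $\pi_1$ by the Calder\'on-Zygmund inequality, and $\pi_2$ by the mean value property and Proposition \ref{pro:split}(2). For $\theta\le1/2$ and $t\in[t_1+\theta^2,1]$ the result is
$$\theta^{-2}\int_{t-\theta^2}^t\int_{B(y,\theta)}\big(|u|^3+|\pi-\pi_B|^{3/2}\big)\le C\theta^{-2}N^3\rho^{\frac3{4m}}+C\theta N^{3/2}.$$
We first choose $\theta=N^{-C}\le1/N$ so that the second term is at most $\varepsilon_*/2$. For large $C_3$ the first term is at most $\varepsilon_*/2$ as well. Then \eqref{eq:CKN} shows that
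$$\|u(t)\|_{C^{3/2}(B(x,2))}\le N^C$$
for $t\in[t_1+\theta^2,1]$, with $C$ independent of $C_3$. By \eqref{eq:epoch}, the same is true for $t\in[t_1,t_1+\theta^2]$.

Consequently $|u-u_\rho|\le N^C\rho$ on $[t_1,1]\times B(x,1)$, and \eqref{eq:weaksmall} gives $|u|\le N^C\rho^{\frac3{2m}}$ there. Interpolation with the $C^{3/2}$-bound yields $|\nabla u(t,x)|\le N^C\rho^{\frac1{2m}}$. Both quantities are at most $1/4$ if $C_3$ is large.
\end{proof}

\subsection{The touching ball}

We fix $\rho$, $L$ and $\ell$ as in Lemmas \ref{lem:conc} and \ref{lem:small}, assume $r\le N^{-C_2}$, and put
$$d:=L+4+d_0/\ell\le\rho^{-C}.$$
Let $R\ge2d$ be a radius, to be chosen below, and suppose that
\begin{equation}\label{eq:rsmall}
r\le\rho^{C}/R
\end{equation}
with $C$ large. Then (G) applies with $h=R+2\rho$. In particular, $\Omega^{R+2\rho}$ is connected, and it contains a point whose distance to the nonempty set $\cC\subset\Omega^{2\rho}$ is at most $R$. It also contains a point whose distance to $\cC$ exceeds $R$. Indeed, its measure is at least $cr^{-3}$, whereas by Lemma \ref{lem:conc} the closed $R$-neighborhood of $\cC$ has measure at most $\rho^{-C}R^3$. By the intermediate value theorem there are points $x_0$ and $x_*$ such that
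$$x_0\in\Omega^{R+2\rho},\qquad x_*\in\cC,\qquad|x_0-x_*|=\dist(x_0,\cC)=R.$$
Let $x_1$ be the point on the segment from $x_*$ to $x_0$ with $|x_1-x_*|=d$.

We first carry the concentration from $x_*$ to $x_1$. With $D=d+2\rho$ we have
$$B(x_*,\rho)\subset B(x_1,D-\rho),\qquad B(x_1,D)\subset B(x_0,R+2\rho)\subset\Omega.$$
By Proposition \ref{pro:split}(3), the interval $I_{x_*}$ contains an interval $I$ of length at least $\rho^C$ on which $\|u(t)\|_{Y_m}\le\rho^{-C}$. In view of \eqref{eq:vort} and \eqref{eq:persist}, Lemma \ref{lem:UC} applies to $\omega$ on $I\times B(x_1,D)$, with a number $K=\rho^{-C}$ which does not depend on $R$. Since $I\subset[t_1+\ell,1]$, we obtain
\begin{equation}\label{eq:lower}
\|\omega\|_{L_2((t_1+\ell,1)\times B(x_1,1))}\ge\exp(-K^{C_1}).
\end{equation}
We now fix $R$ as a power of $K$, so large that $R\ge2d$ and $R':=R-L-3>K^{C_1}$. Then $R\le M^C$, and all the restrictions on $r$, including \eqref{eq:rsmall}, hold for $r\le M^{-C}$.

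Next we pass to the final time. The ball $B(x_0,R)$ lies in $\Omega^{2\rho}\setminus\cC$. By Lemma \ref{lem:small} and \eqref{eq:vort},
$$|\omega|\le1,\quad|\cP\omega|\le|\omega|+|\nabla\omega|\quad\text{on }[t_1,1]\times B(x_0,R').$$
Moreover, $B(x_1,1)\subset B(x_0,R'-d_0/\ell)$ by the choice of $d$. If $|\omega(1)|\le e^{-R^3}$ held throughout $B(x_0,R')$, then Lemma \ref{lem:BU} would bound the left side of \eqref{eq:lower} by $e^{-R'}$, a contradiction. Hence there is a point $y\in B(x_0,R')$ with $|\omega(1,y)|>e^{-R^3}$. The H\"older bound of Lemma \ref{lem:small} shows that
$$|(\varphi_\delta*\omega)(1,y)|\ge e^{-R^3}-N^C\delta^{1/2}\ge\delta$$
for $\delta=\exp(-M^{C_0})$, if $C_0$ is large. Thus $\beta_{u(1)}(\delta)\ge\delta^3$. Returning to the original domain and variables, we have proved the central estimate of this paper.

\begin{The}\label{thm:scale}
Let $q\in(3,\infty)$. There is a constant $C_0$, depending only on $q$, $\Omega$ and the boundary condition, with the following property. Let $M\ge2$ and $0<r\le M^{-C_0}$, and let $u$ be a regular solution of \eqref{eq:NS} on $[T-r^2,T]$ which satisfies \eqref{eq:H1} and \eqref{eq:H2}. Then
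$$\beta_{u(T)}(\delta r)\ge\delta^3,\qquad\text{where}\quad\delta=\exp(-M^{C_0}).$$
\end{The}

\section{Critical spaces and blow-up}\label{sec:blowup}

\subsection{Summation over the scales}

Since the semigroup is bounded on $[0,1]$, we have
\begin{equation}\label{eq:Gsup}
G_f(\tau)\le C\|G_f\|_{L_p((\tau/2,\tau),ds/s)}\le C\|f\|_{X_{qp}},\quad0<\tau\le1.
\end{equation}
Hence a bound $\|u(T-r^2)\|_{X_{qp}}\le M$ implies \eqref{eq:H1}, with $CM$ in place of $M$. If $u$ blows up at $t_+>T$, then by \eqref{eq:Leray} there is a constant $C_4\ge1$ such that
\begin{equation}\label{eq:H2auto}
\eqref{eq:H2}\text{ holds whenever }C_4(t_+-T)\le r^2\le1.
\end{equation}
Suppose now that Theorem \ref{thm:scale} applies, with the same $T$ and $M$, to radii $r_1,\dots,r_n$, at most four of which lie in any interval $[a,2a]$. Then Lemma \ref{lem:sum} with $h_j=\delta r_j$ gives
\begin{equation}\label{eq:count}
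n\le\exp(M^C)\,\|u(T)\|_{X_{qp}}^p.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Let $r_k=2^{-k}\min\{T,1\}^{1/2}$ for $k\ge1$. The smallness condition on $r_k$ in Theorem \ref{thm:scale} fails for at most $C\log M$ indices. By \eqref{eq:count}, the inequality $r_k\|u(T)\|_\infty\ge1$ therefore holds for at most $\exp(M^C)$ indices $k$. This is the assertion.

(2) Let $k_1<\dots<k_n$, and let $s_j\in J_{k_j}$ be positive times with $\|u(s_j)\|_{X_{qp}}\le M$. Put $T=s_n$ and $r_j^2=T-s_j$. If $k_n\ge k_j+2$, then
$$2^{-k_j-2}\le r_j\le2^{-k_j},\qquad t_+-T\le4^{-k_n}.$$
By \eqref{eq:H2auto}, Theorem \ref{thm:scale} applies to $r_j$ as soon as $k_n-k_j\ge C$ and $k_j\ge C\log M$. So \eqref{eq:count} yields $n-C\log M\le\exp(M^C)M^p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
Assertion (1) follows at once from Theorem \ref{thm:main}(2).

For (2), let $c=1/(2C)$ with $C$ from Theorem \ref{thm:main}, and let $\mathcal E$ be the set of those $k$ for which the inequality fails at some $t\in J_k$. If $k\le n$ and $n$ is large, then $\|u(t)\|_{X_{qp}}\le(2\log n)^c$ at such a time. Hence $\#(\mathcal E\cap[1,n])\le\exp(\sqrt{2\log n})\le\sqrt n$.

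In the situation of (3), Theorem \ref{thm:scale} applies with $T=t$ to all $r=2^{-k}$ which satisfy
$$C_4(t_+-t)\le r^2<\min\{t,M^{-2C_0}\}.$$
For $t$ close to $t_+$ there are at least $\frac12\log\frac1{t_+-t}$ such radii, and \eqref{eq:count} gives the claim.
\end{proof}

\subsection{A supercritical criterion}

Barker \& Prange \cite{BP21b} observed that Tao's bounds allow one to go slightly beyond the critical scaling. Theorem \ref{thm:scale} has a consequence of the same type in the Besov scale. Let $\Lambda(\tau)=\log\log(20/\tau)$.

\begin{Cor}\label{cor:super}
Let $q\in(3,\infty)$, $p\in[1,\infty)$ and $c_0=1/(2C_0)$. If $u$ is regular on $(0,t_+)$, $t_+<\infty$, and
$$\sup_{0<t<t_+}\int_0^1\Big(\frac{G_{u(t)}(\tau)}{\Lambda(\tau)^{c_0}}\Big)^p\,\frac{d\tau}\tau<\infty,$$
then $u$ does not blow up at $t_+$.
\end{Cor}

\begin{proof}
In this proof constants may depend on $u$. Suppose that $u$ blows up, and let $T=t_+-4^{-n}$ with $n$ large. By the first inequality in \eqref{eq:Gsup}, we have for $\tau\le r^2\le1$
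$$G_{u(t)}(\tau)\le C\Lambda(\tau)^{c_0}\le C\Lambda(r^2)^{c_0}(r^2/\tau)^\kappa.$$
So \eqref{eq:H1} holds for $r\ge2^{-n}$, $r^2<\min\{T,1\}$, with $M=C(\log n)^{c_0}$. For this value of $M$ we have $\delta=\exp(-C\sqrt{\log n})$. By \eqref{eq:H2auto}, Theorem \ref{thm:scale} applies to at least $n/2$ of the radii $2^{-k}$, $k\le n$. Lemma \ref{lem:sum} with $h=\delta2^{-n}$ gives
$$\frac n2\,\delta^{3p}\le C\sup_{0<\tau\le1}\min\Big\{1,\frac{\sqrt\tau}h\Big\}\Lambda(\tau)^{c_0p}\le C(\log n)^{c_0p}.$$
This is impossible for large $n$.
\end{proof}

\subsection{Regularity of weak solutions}

We close with solutions which are bounded in $L_3$ but are not assumed to satisfy an energy inequality. For $u_0\in L_{3,\sigma}(\Omega)$, we call $u\in L_\infty(0,T;L_{3,\sigma}(\Omega))$ a \emph{mild solution} if
$$u(t)=e^{-tA}u_0-\int_0^te^{-(t-s)A}\PP\div(u\otimes u)(s)\,ds,\quad0\le t<T.$$
By \eqref{eq:smoothing} the integral is continuous with values in $L_2$. In particular, $u$ is bounded and weakly continuous in $L_3$ on $[0,T)$. For the whole space and for no-slip boundaries, uniqueness is classical under the additional assumption of strong continuity in time. Lions \& Masmoudi \cite{LM01} removed this assumption in dimensions $d\ge4$. In three dimensions it can be removed by combining Theorem \ref{thm:main} with Baire's theorem.

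For $f\in L_{3,\sigma}(\Omega)$ let $U(\cdot;f)$ be the maximal solution obtained from \eqref{eq:smoothing} by Kato's iteration \cite{Kat84,Gig86}. It is regular for positive times, and on compact intervals $[0,\tau]$ of existence it belongs to $C([0,\tau];L_3)\cap L_5(0,\tau;L_5)$. The iteration also gives the following stability property.
\begin{enumerate}
\item[(K)] For small $\varepsilon>0$ and each $g\in L_{3,\sigma}(\Omega)$ there is $\tau>0$ such that, whenever $\|f-g\|_3\le\varepsilon$, the solution $U(\cdot;f)$ exists on $[0,\tau]$ and satisfies $\|U(t;f)-g\|_3\le C\varepsilon$ there.
\end{enumerate}

\begin{The}\label{thm:weak}
Each mild solution $u\in L_\infty(0,T;L_{3,\sigma}(\Omega))$ is regular on $(0,T)$ and coincides with $U(\cdot;u_0)$.
\end{The}

\begin{proof}
For $a\in[0,T)$ put $U_a(t)=U(t-a;u(a))$ and $w=u-U_a$. As long as both solutions exist, $w$ is continuous in $L_2$ and
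\begin{equation}\label{eq:diff}
w(t)=-\int_a^te^{-(t-s)A}\PP\div(u\otimes w+w\otimes U_a)(s)\,ds.
\end{equation}

Suppose first that $u$ is regular on $(a,b)$, where $b<T$. Then $w$ satisfies the energy identity inside this interval, and so
$$\frac d{dt}\|w\|_2^2\le C\big(1+\|U_a\|_5^5\big)\|w\|_2^2.$$
Since $w(a)=0$, it follows that $w=0$. By Corollary \ref{cor:rate}(1), $U_a$ cannot blow up in $(a,b]$. Thus $U_a$ exists beyond $b$, and $u=U_a$ on $[a,b]$.

Let $S$ be the relatively closed set of those $t\in(0,T)$ which have no neighborhood on which $u$ is regular. It suffices to show that $S$ is empty. The preceding paragraph, applied on both sides of a given point, shows that $S$ has no isolated points.

Assume that $S\ne\emptyset$, and fix a small $\varepsilon>0$. Let $g$ run through a countable dense subset of $L_{3,\sigma}(\Omega)$ consisting of bounded fields. The sets $\{t\in S:\|u(t)-g\|_3\le\varepsilon\}$ cover $S$, and they are closed in $S$ by weak continuity. By Baire's theorem, one of them has nonempty interior in $S$. For this $g$ there are arbitrarily short intervals $[a,b]$ with $a,b\in S$ and $(a,b)\cap S\ne\emptyset$, such that $\|u(t)-g\|_3\le\varepsilon$ on $[a,b]\cap S$. On each component $(a',b')$ of $[a,b]\setminus S$ we have $u=U_{a'}$. Hence (K) yields
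$$\|u(t)-g\|_3+\|U_a(t)-g\|_3\le C\varepsilon\quad\text{for all } t\in[a,b].$$

By maximal regularity, the embedding $H_2^2\hookrightarrow H_6^1$ and duality, the integral operator in \eqref{eq:diff} maps tensors in $L_2(a,b;L_{6/5})$ boundedly into $L_2(a,b;L_2)$. On $L_2(a,b;L_2)$ its norm is at most $C(b-a)^{1/2}$. Therefore
$$\|w\|_{L_2(a,b;L_2)}\le C\big(\varepsilon+(b-a)^{1/2}\|g\|_\infty\big)\|w\|_{L_2(a,b;L_2)}.$$
If $\varepsilon$ and then $b-a$ are small, we conclude that $u=U_a$ on $[a,b]$. This contradicts $(a,b)\cap S\ne\emptyset$.
\end{proof}

\end{document}
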